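# Gaussian variational inference and expectation propagation beyond the Bernstein–von Mises regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a dimension-free error bound for Gaussian approximations of log-concave generalized linear posteriors with an arbitrary deterministic design. The error is controlled by one-dimensional moment mismatches and by the fourth powers of the off-diagonal fitted covariances, all computable from the approximation itself. The bound covers Gaussian variational inference (VI) and expectation propagation (EP), and remains informative when the dimension $d$ is proportional to the sample size $n$. For Gaussian designs, the VI mean is accurate for $d\ll n^{5/6}$, and this exponent is sharp; the previous theory required $d\ll n^{1/2}$. The EP mean and covariance are accurate for all $d\ll n$, and their total errors stay bounded when $d\asymp n$. We also bound the error of the EP marginal likelihood and prove that the EP fixed point is unique, as conjectured by Dehaene and Barthelmé.

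## 1. Previous results

We measure errors in units of the posterior standard deviation.

**VI.** Katsevich and Rigollet [KR] proved that, when $d^2/n$ is small, Gaussian VI has mean error $O(d^3/n^{3/2})$ and covariance error $O(d^2/n)$ in operator norm. The Laplace approximation has mean error of order $d/\sqrt n$ [K]. Higher-order Laplace expansions reach error $d^{k+1}/n^k$ under bounds on $2k+2$ derivatives [KK]. These expansions require $d=o(n)$ and do not analyse VI or EP.

**EP.** EP [M], whose fixed-point equations are the adaptive TAP equations [OW], is known to be very accurate in practice. Dehaene and Barthelmé [DB1, DB2] analysed it in fixed dimension. They obtained mean error $O(n^{-3/2})$ and variance error $O(n^{-1})$, and conjectured in [DB1] that the fixed point is unique for log-concave sites. VI has the same rates, and [KR] asks whether this reflects a deeper connection. Formal expansions [OPW] suggest that the error of EP is governed by powers of off-diagonal correlations.

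**The regime $d\asymp n$.** Sáenz and Sur [SS] found the limiting posterior marginals for i.i.d. Gaussian designs. TAP formulas are known for linear models with Gaussian designs [QS, CFLM, LY], and with rotationally invariant designs at high temperature [LFSW]. Several of these works allow priors that are not log-concave, but all assume a random-matrix model for the design. To my knowledge, EP had no accuracy guarantee for a general deterministic design in this regime.

## 2. Results

Let $A$ be an $n\times d$ matrix with nonzero rows $a_j$, and write $u=A\theta$. Consider
$$\pi(d\theta)=Z^{-1}\exp\Big(-\tfrac12|\theta|^2-\sum_{j=1}^n\phi_j(u_j)\Big)d\theta, \tag{1}$$
with mean $m$ and covariance $\Sigma$. The functions $\phi_j\in C^4$ are called *sites*. We assume
$$\|A\|^2\le L,\qquad 0\le\phi_j''\le L,\qquad |\phi_j'''|,\,|\phi_j''''|\le L. \tag{H}$$
The constant $L\ge1$ is arbitrary, so there is no high-temperature condition. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $L$. Under (H), the eigenvalues of $\Sigma$ are $\asymp1$.

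This setting includes logistic and probit regression with a Gaussian prior in the usual scaling for $d\asymp n$. Smooth strongly log-concave product priors are included by appending coordinate vectors as rows.

A *site approximation* $q=N(\hat m,\hat S)$ is obtained by replacing each $\phi_j$ in (1) with a quadratic $\tilde\phi_j$ of curvature $\lambda_j\in[0,L]$. Thus $\hat S=(I+A^T\Lambda A)^{-1}$, where $\Lambda=\operatorname{diag}(\lambda_j)$. Put
$$\hat u=A\hat m,\quad C=A\hat SA^T,\quad v_j=C_{jj},\quad q_j=N(\hat u_j,v_j),\quad h_j=\phi_j-\tilde\phi_j .$$
The *tilted marginal* is the one-dimensional law $p_j\propto e^{-h_j}q_j$. Define
$$r_j=\frac{\operatorname{mean}(p_j)-\hat u_j}{v_j},\qquad w_j=\frac{\operatorname{var}(p_j)-v_j}{v_j^2},\qquad \Delta^2=\sum_{i\ne j}C_{ij}^4,\qquad \ell=\max_j|a_j|^2 .$$
Let $\pi_j$ be the posterior law of $u_j$, and let $\mathsf d(\mu,\mu')=\sup\{|\int F\,d(\mu-\mu')|:\ F\in C^2,\ |F'|,|F''|\le1\}$.

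**Theorem 1.** *Under (H), for all $n$ and $d$, every site approximation satisfies*
$$|m-\hat m|\lesssim\sqrt\ell\,\Delta+|r|+\ell|w|,\qquad \|\Sigma-\hat S\|_F\lesssim\Delta+|r|+\sqrt\ell\,|w|,$$
$$\Big(\sum_j\mathsf d(\pi_j,p_j)^2\Big)^{1/2}\lesssim\Delta+|r|+|w| .$$

All Euclidean and Frobenius norms here are unnormalized. The terms $\sqrt\ell\,\Delta$ and $\Delta$ in the first line are attained (Section 7.3).

An *EP fixed point* is a choice of quadratic sites with $r=w=0$ for which $q$ and all cavity laws $e^{\tilde\phi_j}q_j$ are proper Gaussians. Its estimate of $Z$ is $Z_{\rm EP}=\tilde Z\prod_jE_{q_j}e^{-h_j}$, where $\tilde Z$ is the normalizing constant of (1) with sites $\tilde\phi_j$. Write $M_{\rm off}$ for a matrix $M$ with its diagonal set to zero.

**Theorem 2 (EP).**

(a) *Suppose only that $\phi_j\in C^2$ and $0\le\phi_j''(s)\le Le^{L|s|}$. Then EP has exactly one fixed point.*

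(b) *Under (H), this fixed point satisfies Theorem 1 with $r=w=0$, and*
$$|\log Z-\log Z_{\rm EP}|\lesssim\Delta\,\|C_{\rm off}\|_F .$$

Part (a) proves the conjecture of [DB1] under that paper's standing hypotheses, since uniform curvature of the sites can be moved into the Gaussian factor. Part (b) gives an error $o(n)$ in the adaptive TAP free energy whenever $\Delta^2=o(n)$.

The *VI solution* is the Gaussian minimizing $\mathrm{KL}(q\|\pi)$. The next result supplies the connection asked about in [KR]: VI is an approximate EP fixed point.

**Theorem 3 (VI).** *Under (H), the VI solution is a site approximation with $|r_j|\lesssim v_j^3$ and $|w_j|\lesssim v_j^2$. Hence*
$$|m-\hat m|\lesssim\sqrt\ell\,\Delta+\sqrt n\,\ell^3,\qquad \|\Sigma-\hat S\|_F\lesssim\Delta+\sqrt n\,\ell^{5/2}.$$

Since $|C_{ij}|\le\ell$ and $\sum_jC_{ij}^2\le L\ell$, we always have $\Delta\lesssim\sqrt n\,\ell^{3/2}$. So every design with $\ell\asymp d/n$ gives VI and EP mean error $O(d^2/n^{3/2})$. Random designs do better.

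**Theorem 4 (Gaussian designs).** *Let the rows $a_j$ be independent $N(0,\Theta/n)$ with $0\prec\Theta\preceq I$. Suppose $\alpha=(\operatorname{tr}\Theta+\log n)/n\le L$. With probability $1-O(1/n)$, the following bounds hold up to constants, simultaneously for all sites obeying the derivative bounds in (H).*

| Method | Mean error | Covariance error (Frobenius) |
|---|---|---|
| EP | $\alpha^{3/2}$ | $\alpha$ |
| VI | $\alpha^{3/2}+\sqrt n\,\alpha^3$ | $\alpha+\sqrt n\,\alpha^{5/2}$ |

*Conversely, there is an absolute constant $\kappa>0$ with the following property. If $\Theta=I$ and $n^{2/3}/\kappa\le d\le\kappa n$, then with probability tending to one there are sites satisfying (H), with an absolute $L$, whose VI mean error is at least $\kappa\,d^3/n^{5/2}$.*

Thus $n^{5/6}$ is the exact threshold for the VI mean in this class. When $d\asymp n$, the VI mean error can be of order $\sqrt n$, the radius of the posterior, while the EP error is $O(1)$.

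The VI bounds also hold in the example of [KR], which is not globally strongly log-concave.

**Theorem 5 (logistic regression).** *Let $X_j\sim N(0,I_d)$ be independent, with labels from the logistic model with parameter $|\theta_0|\le L$. Take a centered Gaussian or flat prior with precision $0\preceq P\preceq LI$. Let $d\le n^{5/6}$ and $\alpha=(d+\log n)/n$. With probability tending to one, the VI solution satisfies*
$$\sqrt n\,|m-\hat m|\lesssim\alpha^{3/2}+\sqrt n\,\alpha^3,\qquad n\|\Sigma-\hat S\|_F\lesssim\alpha+\sqrt n\,\alpha^{5/2}.$$

**Scope.** Unlike [KR], we use convexity and the generalized linear structure. The constants can grow exponentially in a power of $L$. We make no claim about convergence of the EP iteration.

**Method.** We construct an approximate Stein kernel $(I+A^T\Omega(u)A)^{-1}$, where the diagonal matrix $\Omega(u)$ comes from the one-dimensional Stein kernels of the tilted marginals. The EP variance equations then become the coherent potential approximation [So] for this random resolvent. We justify that approximation with a martingale flow, in the spirit of [SW]. The only randomness used is that of a posterior sample.

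## 3. Preliminaries

We use the following standard facts about a 1-strongly log-concave law $\mu$.

- It is a 1-Lipschitz image of the standard Gaussian [Ca]. Hence it satisfies Gaussian concentration and the Poincaré inequality $\operatorname{Var}f\le E|\nabla f|^2$.
- The Talagrand and log-Sobolev inequalities [BGL] give $W_2(\nu,\mu)^2\le E_\nu|\nabla\log(d\nu/d\mu)|^2$.

For random vectors, Cauchy–Schwarz applied to each row gives
$$\|\operatorname{Cov}(X',X)\|_F\le\|\operatorname{Cov}X\|^{1/2}\|X'\|_{L^2}. \tag{2}$$
So if two coupled vectors have bounded covariance operators, their covariances differ in Frobenius norm by at most a constant times their $L^2$ distance.

**Normalization.** Moving a quadratic in $u_j$ from the Gaussian factor into both $\phi_j$ and $\tilde\phi_j$ changes neither $\pi$, $q$ nor $p_j$. By translating $\theta$ and moving linear terms, we arrange that
$$\hat m=0,\qquad \tilde\phi_j(s)=\lambda_js^2/2 .$$
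Next move $u_j^2/(4L)$ into each site and replace $\theta$ by $(I-A^TA/(2L))^{1/2}\theta$. This changes norms by bounded factors. After enlarging $L$, we may assume throughout Sections 3–5 that
$$1/L\le\phi_j'',\ \lambda_j\le L-1/L. \tag{3}$$

Define the cavity variances by $1/c_j=1/v_j-\lambda_j$, so that $p_j\propto\exp(-s^2/(2c_j)-\phi_j(s))$. The Sherman–Morrison formula gives $0<c_j\le\ell$, and hence $v_j\asymp c_j$.

Since $A^T(\Lambda+I/L)A\preceq\hat S^{-1}$, we also have
$$C\preceq(\Lambda+I/L)^{-1},\qquad C\Lambda C\preceq\vartheta C,\qquad \vartheta=\frac{L^2}{1+L^2}<1. \tag{4}$$

**Lemma 1.** *Let $0<c\le L$, let $\phi$ satisfy (H), and let $p\propto e^{-U}$ with $U=s^2/(2c)+\phi$ and mean $\mu$. Its Stein kernel*
$$t(s)=e^{U(s)}\int_s^\infty(x-\mu)e^{-U(x)}dx$$
*satisfies $\operatorname{Cov}_p(s,f)=E_p[tf']$. Define*
$$\omega=\frac1t-\frac1c,\qquad \xi=\frac{\omega}{1+c\omega}=\frac{c-t}{c^2}.$$
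*Then $0\le\omega\le L$ and $|\omega'|,|\xi'|,|\xi''|\lesssim1$. If $\mu=0$, then*
$$\phi'+\omega't=\omega s, \tag{5}$$
*and every $F$ with $|F'|,|F''|\le1$ can be written as $F-E_pF=sg-tg'$ with $|g|,|g'|\lesssim1$.*

*Proof.* Put $k(s)=e^{U(s)}\int_s^\infty(F-E_pF)e^{-U}$, so that $U'k-k'=F-E_pF$. The choice $F(s)=s$ gives $k=t$. With $\mathcal Lf=-f''+U'f'$, differentiation yields
$$(\mathcal L+U'')k=F',\qquad(\mathcal L+2U'')k'=F''-U'''k,\qquad(\mathcal L+3U'')t''=-U''''t-3U'''t'.$$
These functions grow at most polynomially. By the Feynman–Kac formula, such a solution of $(\mathcal L+W)f=R$ with $\inf W>0$ lies between $\inf R/W$ and $\sup R/W$. Therefore
$$(1/c+L)^{-1}\le t\le c,\qquad |t'|,|t''|\lesssim c^2,\qquad |k|,|k'|\lesssim c .$$
The bounds on $\omega$ and $\xi$ follow. When $\mu=0$, dividing $U't-t'=s$ by $t$ gives (5), and $g=k/t$ has the required properties. ∎

We will deform each site. Dropping the index $j$, for $\beta\in[-1,1]$ let
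$$\phi^\beta(s)=(1-|\beta|)\phi(s)+\beta_+Ls^2/2+b(\beta)s,\qquad p^\beta\propto e^{-s^2/(2c)-\phi^\beta(s)} .$$
Here $b(\beta)$ is the unique number for which $p^\beta$ has mean zero. It is continuous, and smooth on each side of $0$. Let $\sigma^2(\beta)$ be the variance of $p^\beta$. The sites $\phi^\beta$ satisfy (H).

**Lemma 2.** *The number $b(0)$ has the sign of $r$, with $|b(0)|\asymp|r|$. With $\psi=\phi^\beta-\phi$,*
$$|\sigma^2(0)-v|\lesssim c^2(|w|+|r|),\qquad |\sigma^2(\beta)-\sigma^2(0)|\gtrsim c^2|\beta|,$$
$$|\psi'(0)|\lesssim|r|+c|\beta|,\qquad |\psi''|,|\psi'''|\lesssim|\beta| .$$

*Proof.* Add $bs$ to $\phi$. The derivative of the mean in $b$ is minus the variance, which is $\asymp c$. The derivative of the variance is $-E(s-\mu)^3=-2E[tt']=O(c^3)$. This proves the claims about $b(0)$ and $\sigma^2(0)$.

For $\beta\ne0$ let $f=\partial_\beta\phi^\beta$, and take expectations under $p^\beta$. By (3), $1/L\le f''\le L$, and $|f'''|\le L$. Because the mean stays zero,
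$$0=\operatorname{Cov}(s,f)=E[tf']=f'(0)Et+f''(0)E[tt']+O(c^2).$$
Thus $|f'(0)|\lesssim c$. Integrating in $\beta$ gives the bounds on $\psi$.

Let $P_2$ be the monic orthogonal polynomial of degree two for $p^\beta$. Since $\operatorname{Cov}(s,f)=0$, we have $\partial_\beta\sigma^2=-E[P_2f]$. Subtract from $f$ its linear interpolant at the two roots of $P_2$. The remainder at $s$ is $\frac12f''(\zeta_s)P_2(s)$ for some $\zeta_s$, so $E[P_2f]\ge EP_2^2/(2L)$. Finally, $p^\beta$ has density $O(c^{-1/2})$, and $\{|P_2|\le x^2\}$ has length at most $4x$. Hence $EP_2^2\gtrsim c^2$. ∎

Below, $\psi'(u)$ denotes the vector $(\psi_j'(u_j))_j$, and similarly for other site functions.

**Lemma 3.** *Let $\nu$ be (1) with sites $\phi_j+\psi_j$, also satisfying (H). Then $W:=W_2(\pi,\nu)\le\|A^T\psi'(u)\|_{L^2(\nu)}$. Moreover, for some diagonal $0\preceq\bar\Lambda\preceq LI$,*
$$(I+A^T\bar\Lambda A)(m-E_\nu\theta)=A^TE_\nu\psi'(u)+O(\sqrt\ell\,W).$$

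*Proof.* The first claim is the transport inequality above. Couple $\theta\sim\pi$ and $\theta^*\sim\nu$ optimally. Each score has mean zero, so
$$m-E_\nu\theta+A^TE[\phi'(u)-\phi'(u^*)]=A^TE_\nu\psi' .$$
Write $\phi_j'(u_j)-\phi_j'(u_j^*)=\zeta_j(u_j-u_j^*)$. Here $\zeta_j\in[0,L]$ is an $L$-Lipschitz function of $(u_j,u_j^*)$, so $\operatorname{Var}\zeta_j\lesssim\ell$. Take $\bar\Lambda=\operatorname{diag}(E\zeta_j)$ and bound $\operatorname{Cov}(\zeta_j,u_j-u_j^*)$ by Cauchy–Schwarz. ∎

## 4. Proof of Theorem 1

### Step 1. A calibrated model

For $\beta\in[-1,1]^n$, let $\nu_\beta$ be (1) with sites $\phi_j^{\beta_j}$. Let $t_j,\omega_j,\xi_j$ be the functions of Lemma 1 for $p_j^{\beta_j}$, evaluated at $u_j$. Put
$$\hat\xi_j=\frac{\lambda_j}{1+c_j\lambda_j}=\frac{c_j-v_j}{c_j^2}.$$
The map $\beta\mapsto E_{\nu_\beta}\xi-\hat\xi$ is continuous by dominated convergence. Its $j$th coordinate is negative when $\beta_j=-1$, where $\omega_j\equiv0$. It is positive when $\beta_j=1$, where $\omega_j\equiv L$. The Poincaré–Miranda theorem gives a $\beta$ with
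$$E_{\nu_\beta}\xi=\hat\xi. \tag{6}$$
Fix this $\beta$ and write $\nu=\nu_\beta$. Expectations in this section are under $\nu$. We first show that $q$ approximates $\nu$, and then that $\beta$ is small.

### Step 2. Resolvent identities

Let $\Omega,\Xi,\mathsf c$ be the diagonal matrices with entries $\omega_j,\xi_j,c_j$. Define
$$\Gamma=(I+A^T\Omega A)^{-1},\quad G=A\Gamma A^T,\quad D=I+\mathsf c\,\Omega,\quad J=AA^T-\mathsf c .$$
Since $I+J\Xi=(I+AA^T\Omega)D^{-1}$, we have
$$B:=(I+J\Xi)^{-1}=D(I-G\Omega),\qquad Y:=BJ=DGD-\mathsf cD,\qquad BA=DA\Gamma. \tag{7}$$
Regard these matrices as functions of $\xi$ on the box corresponding to $\omega\in[0,L]^n$. All have operator norm $O(1)$ there, and $Y$ is symmetric.

A hat denotes evaluation at $\hat\xi$, that is, at $\Omega=\Lambda$. As $v_j=c_j/\hat D_j$,
$$\hat Y=\hat D\,C_{\rm off}\,\hat D. \tag{8}$$
The resolvent identity gives
$$\partial_{\xi_k}B=-Ye_ke_k^TB,\qquad B-\hat B=-\hat Y(\Xi-\hat\Xi)B. \tag{9}$$
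We also note that $\Omega-\Lambda=\hat D(\Xi-\hat\Xi)D$.

### Step 3. A fourth-moment estimate

Write $\|M\|_4^4=\sum_{ij}M_{ij}^4$ and $\|M\|_{S_4}^4=\operatorname{tr}[(MM^T)^2]$, and let $\circ$ be the entrywise product. Then
$$\|M\|_4^4\le\sum_i|M_{i\cdot}|^4\le\|M\|_{S_4}^4. \tag{10}$$
For symmetric $Q$, the row sums give $\|Q\circ Q\|\le\|Q\|^2$. By Cauchy–Schwarz,
$$\begin{aligned}\|Q\circ Y\|_{S_4}^4&=\sum_{abcd}(Y_{ab}Q_{bc}Y_{cd}Q_{da})(Q_{ab}Y_{bc}Q_{cd}Y_{da})\\&\le\operatorname{tr}\big[((Y\circ Y)(Q\circ Q))^2\big]\le\|Q\|^4\|Y\|_4^4.\end{aligned} \tag{11}$$

By Caffarelli's theorem, $\xi$ can be realized as an $O(1)$-Lipschitz function of a Brownian motion at time one. Its Doob martingale $\xi(\tau)$ is continuous and stays in the box. By (6), it starts at $\hat\xi$. The heat semigroup preserves Lipschitz constants, so its quadratic covariation is $Q\,d\tau$ with $Q\succeq0$ and $\|Q\|\lesssim1$. Itô's formula and (9) give
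$$dB=-Y\,d\Xi\,B+Y(Q\circ Y)B\,d\tau,\qquad dY=-Y\,d\Xi\,Y+Y(Q\circ Y)Y\,d\tau .$$
The drift of $\|Y\|_4^4$ is therefore at most
$$4\|Y\|_4^3\,\|Y(Q\circ Y)Y\|_4+6\|Q\|\operatorname{tr}[(Y\circ Y)^3]\le10\|Q\|\|Y\|^2\|Y\|_4^4,$$
by (10) and (11). Gronwall's inequality and (8) yield $E\|Y\|_4^4\lesssim\Delta^2$ for all $\tau\le1$. Integrating the drift of $B$ and using (11) then gives $\|EB-\hat B\|_{S_4}^4\lesssim\Delta^2$. At $\tau=1$, define $\rho_i\ge0$ by
$$\rho_i^4=E\sum_kY_{ik}^4+|(EB-\hat B)_{i\cdot}|^4.\qquad\text{Then}\quad\sum_i\rho_i^4\lesssim\Delta^2. \tag{12}$$

Put $y_i=EY_{ii}$. For any unit vector $z$, the Poincaré inequality and (9) give
$$\operatorname{Var}Y_{ii}\lesssim E\sum_kY_{ik}^4,\qquad\operatorname{Var}(Bz)_i\lesssim E\max_kY_{ik}^2 .$$
Consequently,
$$|y_i|\le\rho_i,\qquad\|Y_{ii}-y_i\|_{L^2}\lesssim\rho_i^2,\qquad\|((B-\hat B)z)_i\|_{L^2}\lesssim\rho_i. \tag{13}$$

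### Step 4. The approximate Stein kernel

Write $\nu\propto e^{-V}$. For a vector field $X$, put $\delta X=X\cdot\nabla V-\operatorname{div}X$, so that $E[f\,\delta X]=E[X\cdot\nabla f]$. For $b\in\mathbb R^d$,
$$\operatorname{div}(\Gamma b)=-\sum_j\omega_j'G_{jj}\,a_j^T\Gamma b .$$
Combining this with (5) gives the central identity
$$\delta(\Gamma b)=b\cdot\theta+b^T\Gamma A^T\eta,\qquad \eta_j=\omega_j'(G_{jj}-t_j)=\xi_j'Y_{jj}. \tag{14}$$
Here we used $t_j=c_j/D_j$ and $\xi_j'=\omega_j'/D_j^2$.

Let $\varepsilon_i^2=E[(G\eta)_i^2+Y_{ii}^2]$. By (12) and (13),
$$|\varepsilon|^2\lesssim\sum_iEY_{ii}^2\lesssim|y|^2+\Delta^2. \tag{15}$$
If $|g|,|g'|\lesssim1$, then (14) and the product rule give
$$u_ig(u_i)-t_ig'(u_i)=\delta\big(g(u_i)\Gamma a_i\big)+R,\qquad\|R\|_{L^2}\lesssim\varepsilon_i, \tag{16}$$
with $R=g'(u_i)(G_{ii}-t_i)-g(u_i)(G\eta)_i$. Taking expectations and using Lemma 1, the law $\nu_i$ of $u_i$ satisfies
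$$\mathsf d(\nu_i,p_i^{\beta_i})\lesssim\varepsilon_i. \tag{17}$$

Write $\partial_k=\partial/\partial u_k$. Suppose that $H(u)$ satisfies $|\partial_kH|\le|Y_{ik}|\zeta_k$ for $k\ne i$, for a random vector $\zeta$ with $|\zeta|\lesssim1$. We claim that
$$|\operatorname{Cov}(\xi_i,H)|\lesssim\rho_i^2+E|\partial_iH|+\min(\varepsilon_i,1)\sqrt{\operatorname{Var}H}. \tag{18}$$
If $\varepsilon_i>1$, this holds because $\xi_i$ is bounded. Otherwise apply Lemma 1 with $F=\xi_i$. By (16),
$$\operatorname{Cov}(\xi_i,H)=E\Big[g(u_i)\sum_kG_{ik}\,\partial_kH\Big]+\operatorname{Cov}(R,H).$$
For $k\ne i$ we have $|G_{ik}|\le|Y_{ik}|$. These terms contribute at most a constant times $E(\sum_kY_{ik}^4)^{1/2}\le\rho_i^2$. This proves (18).

### Step 5. The diagonal of $Y$

Let $N=E[(\Xi-\hat\Xi)B]$ and $\gamma_i=\operatorname{Var}\xi_i$. Put $N'=N+\operatorname{diag}(\gamma_iy_i)\hat B$. For a unit vector $z$, take
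$$H=(Bz)_i+y_i(\hat Bz)_i\,\xi_i .$$
By (6), $\operatorname{Cov}(\xi_i,H)=(N'z)_i$. By (9), $H$ satisfies the hypothesis of (18), and
$$\partial_iH=-\xi_i'\big[(Y_{ii}-y_i)(Bz)_i+y_i((B-\hat B)z)_i\big].$$
Thus (13) gives $E|\partial_iH|\lesssim\rho_i^2$ and $\operatorname{Var}H\lesssim\rho_i^2$. Taking the supremum over $z$ in (18), we get $|N'_{i\cdot}|\lesssim\rho_i^2+\rho_i\sqrt{\varepsilon_i}$. Hence
$$\|N'\|_F^2\lesssim\Delta^2+\Delta|\varepsilon|. \tag{19}$$

By (9),
$$EY-\hat Y=-\hat YNJ=\hat Y\operatorname{diag}(\gamma_iy_i)\hat Y-\hat YN'J. \tag{20}$$
Let $\gamma=\operatorname{diag}(\gamma_i)$. Since $\hat Y$ has zero diagonal, the diagonal of (20) reads
$$y=(\hat Y\circ\hat Y)\gamma y+O(\|N'\|_F). \tag{21}$$

This linear system is stable. Indeed, $\xi_k$ lies in $[0,1/c_k]$ and has mean $\hat\xi_k$, so
$$\gamma_k\le\hat\xi_k(1/c_k-\hat\xi_k)=\frac{\lambda_k}{c_k\hat D_k^2}.$$
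Using (8) and (4),
$$\sum_k\hat Y_{jk}^2\gamma_kc_k\le\hat D_j^2\sum_{k\ne j}C_{jk}^2\lambda_k\le\vartheta\hat D_j^2(v_j-\lambda_jv_j^2)=\vartheta c_j .$$
The nonnegative matrix $(\hat Y\circ\hat Y)\gamma$ thus has spectral radius at most $\vartheta$. So the symmetric matrix $\gamma^{1/2}(\hat Y\circ\hat Y)\gamma^{1/2}$ has norm at most $\vartheta$.

Multiplying (21) by $\gamma^{1/2}$ gives $|\gamma^{1/2}y|\lesssim\|N'\|_F$. Substituting this back into (21) gives $|y|\lesssim\|N'\|_F$. Now (15) and (19) imply $|\varepsilon|^2\lesssim\Delta^2+\Delta|\varepsilon|$, and therefore
$$|\varepsilon|+\|\eta\|_{L^2}+\|N\|_F\lesssim\Delta. \tag{22}$$
The rows of $\hat Y$ have norm $O(\sqrt\ell)$, so the first equality in (20) also gives $|y|\lesssim\sqrt\ell\,\Delta$.

### Step 6. The moments of $\nu$

By (14), $\operatorname{Cov}\theta=E\Gamma-\operatorname{Cov}(\Gamma A^T\eta,\theta)$. The resolvent identity and (7) give $E\Gamma-\hat S=-\hat SA^T\hat DNA$. From (2) and (22),
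$$\|\operatorname{Cov}_\nu\theta-\hat S\|_F\lesssim\Delta. \tag{23}$$

For a unit vector $b$, let $x=A\Gamma b$ and $X_j=\xi_j'x_j$, so that $|x|,|X|\lesssim1$. The Jacobian of $X$ with respect to $\theta$ is
$$\operatorname{diag}(\xi_j''x_j)A-\operatorname{diag}(\xi_j')\,G\operatorname{diag}(\omega_j'x_j)A .$$
Its Frobenius norm is $O(\sqrt\ell)$, so $\sum_j\operatorname{Var}X_j\lesssim\ell$. Taking expectations in (14),
$$b\cdot E\theta=-EX\cdot y-\sum_j\operatorname{Cov}(X_j,Y_{jj}).$$
The bound on $|y|$, together with (12) and (13), gives
$$|E_\nu\theta|\lesssim\sqrt\ell\,\Delta. \tag{24}$$

### Step 7. Returning to $\pi$

The mean of $\xi_j$ is $(c_j-v_j)/c_j^2$ under $\nu$, and $(c_j-\sigma_j^2(\beta_j))/c_j^2$ under $p_j^{\beta_j}$. By (17), $|\sigma_j^2(\beta_j)-v_j|\lesssim c_j^2\varepsilon_j$. Lemma 2 and (22) then give
$$|\beta|\lesssim\Delta+|r|+|w| .$$

Let $\psi_j=\phi_j^{\beta_j}-\phi_j$. We have $\operatorname{Var}u_j\le\ell$. Lemma 2 and a Taylor expansion about $Eu_j$ give
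$$|E\psi_j'|\lesssim|r_j|+\ell|\beta_j|+|Eu_j|,\qquad\operatorname{Var}\psi_j'\lesssim\ell\beta_j^2 .$$
Using (24),
$$|E\psi'|\lesssim\sqrt\ell\,\Delta+|r|+\ell|w|,\qquad \|\psi'\|_{L^2}\lesssim\sqrt\ell\,\Delta+|r|+\sqrt\ell\,|w|. \tag{25}$$
By Lemma 3, $W=W_2(\pi,\nu)\lesssim\|\psi'\|_{L^2}$.

The mean bound now follows from Lemma 3, (24) and (25). The covariance bound follows from (2), (23) and the bound on $W$.

For the marginals, the optimal coupling gives $\sum_j\mathsf d(\pi_j,\nu_j)^2\lesssim W^2$. The one-dimensional transport inequality and Lemma 2 give $\mathsf d(p_j^{\beta_j},p_j)\lesssim|r_j|+|\beta_j|$. Combining these with (17) and (22) completes the proof. ∎

## 5. The marginal likelihood: proof of Theorem 2(b)

At an EP fixed point, the Poincaré and Cramér–Rao inequalities for $p_j$ give $1/c_j\le1/v_j\le1/c_j+E_{p_j}\phi_j''$. Thus
$$0\le\lambda_j\le E_{p_j}\phi_j'', \tag{26}$$
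and Theorem 1 applies. We keep the notation of its proof.

We first show that, for every matrix $M$ with zero diagonal,
$$\Big|\sum_{i,j}M_{ij}E_\pi[h_i'h_j']\Big|\lesssim\|M\|_F\Delta+\|M\|\Delta^2. \tag{27}$$
Let $f_j=h_j'+\psi_j'$. By (5), $f_i=sg-t_ig'$ with $g=\omega_i-\lambda_i$. Hence (16) gives $|E_\nu f_i|\lesssim\varepsilon_i$. For a unit vector $z$ with $z_i=0$, it also gives
$$\operatorname{Cov}_\nu(f_i,z\cdot f)=E_\nu\Big[(\omega_i-\lambda_i)\sum_jG_{ij}z_jf_j'\Big]+O(\varepsilon_i)=\hat D_i\operatorname{Cov}_\nu(\xi_i,H)+O(\varepsilon_i),$$
where $H=\sum_jY_{ij}z_jf_j'/D_j$. This $H$ is bounded. By (9), $\partial_kH=Y_{ik}\zeta_k$ for every $k$, with $|\zeta|\lesssim1$. So (18) bounds the last display by $O(\rho_i^2+\varepsilon_i)$. It follows that
$$|E_\nu f|+\|(\operatorname{Cov}_\nu f)_{\rm off}\|_F\lesssim\Delta .$$
By (25), $h'(u)$ under $\pi$ and $f(u)$ under $\nu$ can be coupled at $L^2$ distance $O(\Delta)$. Both have bounded covariance operators. So the same bound holds for $h'(u)$ under $\pi$, which proves (27).

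For $0\le\tau<1$, let $C_\tau=\operatorname{diag}(v_j)+\tau C_{\rm off}$. By (4), $0\prec C_\tau\preceq(\Lambda+I/L)^{-1}$. The design $A_\tau=(C_\tau^{-1}-\Lambda)^{-1/2}$ therefore satisfies (H).

Keep the sites $\phi_j,\tilde\phi_j$, and call the resulting posterior $\pi_\tau$. Under its site approximation, $u\sim N(0,C_\tau)$. The tilted marginals are unchanged, so this is again an EP fixed point, and $\Delta$ is replaced by $\tau^2\Delta$.

Set $\Phi(\tau)=\log E_{N(0,C_\tau)}e^{-\sum_jh_j(u_j)}$. Convexity of the sites and (4) give uniform integrability up to $\tau=1$, and $\Phi(1)-\Phi(0)=\log Z-\log Z_{\rm EP}$. Gaussian interpolation gives
$$\Phi'(\tau)=\tfrac12\sum_{i\ne j}C_{ij}E_{\pi_\tau}[h_i'h_j'].$$
Apply (27) with $M=C_{\rm off}$, and use $\|C_{\rm off}\|\lesssim1$ and $\Delta\lesssim\|C_{\rm off}\|_F$. ∎

## 6. Uniqueness: proof of Theorem 2(a)

We regard the moment mismatches as a map of the $2n$ site coefficients, defined on the open set where $q$ and the cavities are proper. This set contains $\{\lambda\ge0\}$. We show that every zero is nondegenerate, and then count zeros by a homotopy.

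**A variance comparison.** At a fixed point, every quadratic $f$ satisfies
$$\operatorname{Var}_{p_j}f\le(c_j/v_j)\operatorname{Var}_{q_j}f. \tag{28}$$
The argument follows the improved Poincaré inequality of [CFM]. Write $p_j\propto e^{-U}$, and solve $U'k-k'=f-Ef$ as in Lemma 1. Integration by parts and the Poincaré inequality give
$$\operatorname{Var}f=E[kf']=E[k'^2+U''k^2]\ge\big((Ek)^2+2\operatorname{Var}k\big)/c_j .$$
By Cauchy–Schwarz,
$$E[kf']^2\le\big((Ek)^2+2\operatorname{Var}k\big)\big((Ef')^2+\tfrac12\operatorname{Var}f'\big).$$
Hence $\operatorname{Var}f\le c_j((Ef')^2+\frac12\operatorname{Var}f')$. Since $f'$ is affine and $p_j,q_j$ have the same first two moments, this is (28).

**Nondegeneracy.** Perturb each $\tilde\phi_j$ in the direction of a quadratic $f_j$. Put $F=\sum_jf_j(u_j)$ and $F_j=E_q[F\mid u_j]$, which is quadratic. Up to constants, $\log q_j$ varies by $-F_j$ and $\log p_j$ varies by $-(F_j-f_j)$.

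If the perturbation lies in the kernel of the Jacobian, then
$$\operatorname{Cov}_{p_j}(F_j-f_j,\cdot)=\operatorname{Cov}_{q_j}(F_j,\cdot)\quad\text{on quadratics}. \tag{29}$$
By Cauchy–Schwarz, (28) and (29),
$$(\operatorname{Var}_qF_j)^2\le\operatorname{Var}_{p_j}(F_j-f_j)\operatorname{Var}_{p_j}F_j\le\frac{c_j}{v_j}\operatorname{Cov}_q(F_j,F_j-f_j)\operatorname{Var}_qF_j .$$
As $v_j/c_j=1-\lambda_jv_j$, this says that $\operatorname{Cov}_q(F_j,f_j)\le\lambda_jv_j\operatorname{Var}_qF_j$. Summing over $j$,
$$\operatorname{Var}_qF\le\sum_j\lambda_jv_j\operatorname{Var}_qF_j. \tag{30}$$

Write $\theta=\hat m+\hat S^{1/2}z$ and $F=x\cdot z+z^TMz+\text{const}$, with $M$ symmetric. With $b_j=\hat S^{1/2}a_j$,
$$v_j\operatorname{Var}_qF_j=(b_j\cdot x)^2+2(b_j^TMb_j)^2/v_j\le(b_j\cdot x)^2+2|Mb_j|^2 .$$
Now $\sum_j\lambda_jb_jb_j^T=I-\hat S\prec I$, whereas $\operatorname{Var}_qF=|x|^2+2\|M\|_F^2$. So (30) forces $F$ to be constant. By (29), every $f_j$ is then constant. The Jacobian is invertible.

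**Counting zeros.** Replace $\phi_j$ by $\tau\phi_j$, for $0\le\tau\le1$. At a fixed point, integration by parts under $p_j$ gives
$$\tilde\phi_j'(\hat u_j)=\tau E_{p_j}\phi_j',\qquad\lambda_jv_j=\tau E_{p_j}[(s-\hat u_j)\phi_j']. \tag{31}$$
Since $\hat m=-\sum_ja_j\tilde\phi_j'(\hat u_j)$, it follows that
$$|\hat m|^2+\tau\sum_jE_{p_j}[s\phi_j'(s)]=\sum_j\lambda_jv_j\le n .$$
Convexity gives $s\phi_j'(s)\ge s\phi_j'(0)$, so $\hat m$ is bounded uniformly in $\tau$.

Each $p_j$ then has bounded mean and is sub-Gaussian with variance parameter $c_j\le|a_j|^2$. By (26), (31) and the growth assumption, all site coefficients are bounded, with $\lambda\ge0$. The zero set over $\tau\in[0,1]$ is therefore compact.

The map and its Jacobian are continuous in $\tau$. By the implicit function theorem, the number of zeros is locally constant in $\tau$. At $\tau=0$, (31) shows that the only zero consists of constant sites. ∎

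## 7. Variational inference and random designs

### 7.1 Proof of Theorem 3

Write $\pi\propto e^{-V}$. For strongly convex $V$, the VI solution is the unique solution of
$$E_q\nabla V=0,\qquad E_q\nabla^2V=\hat S^{-1}; \tag{32}$$
see [KR, Section 2]. These equations say that $q$ is the site approximation in which $\tilde\phi_j$ is the $L^2(q_j)$-projection of $\phi_j$ onto quadratics. In particular, $\lambda_j=E_{q_j}\phi_j''\in[0,L]$.

We apply the Hermite cancellation of [KR] to one site at a time. Let $v=v_j$ and $H(z)=h_j(\hat u_j+\sqrt v\,z)$, with $z$ standard normal. Then $H$ is orthogonal to quadratics. Taylor's theorem gives
$$H=\tfrac16v^{3/2}\phi_j'''(\hat u_j)\,\mathrm{He}_3+O\big(v^2(1+z^4)\big),$$
where $\mathrm{He}_k$ is the $k$th Hermite polynomial.

We have $|H(0)|,|H'(0)|\lesssim1$, and $H''\ge-\lambda_jv\ge-\vartheta$ by (4). Thus $e^{-H}\le\exp(\vartheta z^2/2+O(1+|z|))$. Expanding $e^{-H}$ to second order,
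$$E[ze^{-H}]=\tfrac12E[zH^2]+O(v^{9/2}),\qquad E[(z^2-1)e^{-H}]=\tfrac12E[(z^2-1)H^2]+O(v^{9/2}). \tag{33}$$
Also $1\le Ee^{-H}\le1+O(v^3)$. The first expression in (33) is $O(v^{7/2})$ because $z\,\mathrm{He}_3^2$ is odd. The second is $O(v^3)$. Rescaling gives $|r_j|\lesssim v^3$ and $|w_j|\lesssim v^2$. Now apply Theorem 1. ∎

### 7.2 The upper bounds in Theorem 4

These follow from Theorems 2 and 3 and the next lemma with $P=I$. The lemma is uniform in $\lambda$, because the fitted $\lambda$ depends on the design.

**Lemma 4.** *Let $A$ and $\alpha$ be as in Theorem 4, and fix $0\preceq P\preceq LI$. With probability $1-O(1/n)$, we have $\|A\|\lesssim1$, $\ell\lesssim\alpha$, and*
$$\big\|\big(A(P+A^T\Lambda A)^{-1}A^T\big)_{\rm off}\big\|_4^2\lesssim\alpha$$
*for all $\lambda\in[0,L]^n$ such that $P+A^T\Lambda A\succeq I/L$.*

*Proof.* By Chevet's inequality and Gaussian concentration [V], with probability $1-O(1/n)$ the matrix $A$ lies in a convex set $\mathcal G$ defined by
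$$\|A\|\lesssim1,\qquad\max_j|a_j|\lesssim\sqrt\alpha,\qquad\|A\|_{2\to4}\lesssim n^{-1/4}+\sqrt\alpha .$$
Suppose first that $\alpha\le n^{-1/2}$. For any matrix $S$ of bounded norm,
$$\|ASA^T\|_4^4\lesssim\|A\|_{2\to4}^4\sum_j|a_j|^4\lesssim\alpha^2,$$
which proves the claim. We may therefore assume $\alpha>n^{-1/2}$, so that $\|A\|_{2\to4}\lesssim\sqrt\alpha$.

Condition on $\mathcal G$. The conditional law is $n$-strongly log-concave and is invariant under sign changes of rows. Choose $f\in C_c^\infty$ equal to $1/x$ on a fixed interval containing all the spectra in the statement. For $\|\lambda-\lambda'\|_\infty\le\epsilon$, put
$$T=f(P+A^T\Lambda A)-f(P+A^T\Lambda'A),\qquad M=ATA^T .$$
Fourier inversion and Duhamel's formula show that the first derivative of the matrix function $f$ is bounded in both operator and Frobenius norm. They also give $\|D^2f[E,E']\|_F\lesssim\|E\|_F\|E'\|$. Hence, on $\mathcal G$,
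$$\|T\|\lesssim\epsilon,\qquad\|dT\|_F\lesssim\epsilon\|dA\|_F .$$

Each of the three terms of $dM$ is, up to transposition, of the form $EA^T$ with $\|E\|_F\lesssim\epsilon\|dA\|_F$. Since $\|EA^T\|_4\le\|A\|_{2\to4}\|E\|_F$, the map $A\mapsto M$ is $O(\epsilon\sqrt\alpha)$-Lipschitz from $\|\cdot\|_F$ to $\|\cdot\|_4$.

For $i\ne j$, the entry $M_{ij}$ has mean zero by sign symmetry. Concentration gives $EM_{ij}^4\lesssim\epsilon^4\alpha^2/n^2$, so $E\|M_{\rm off}\|_4\lesssim\epsilon\sqrt\alpha$. Applying concentration again, for $x\ge1$,
$$\|M_{\rm off}\|_4\lesssim x\epsilon\sqrt\alpha\quad\text{with probability at least }1-e^{-nx^2}.$$
The same holds for $M=Af(P)A^T$ with $\epsilon=1$.

Now chain from $\lambda=0$ along the dyadic grids of $[0,L]^n$. At level $k\ge0$ there are at most $2^{(k+1)n}$ links, each with $\epsilon\lesssim2^{-k}$. Take $x^2=k+2$. The failure probabilities sum to $O(e^{-n})$, and the increments sum to $O(\sqrt\alpha)$. ∎

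### 7.3 Lower bounds

Let $\chi(s)$ be $\epsilon s^3/6+s^4/24$ times a fixed smooth cutoff equal to one near zero, where $0<\epsilon\le1$. Fix a constant $\lambda\ge1+2\sup|\chi''|$ independent of $\epsilon$. Put
$$q=N\big(0,(I+\lambda A^TA)^{-1}\big),\qquad \sigma_j=\operatorname{sign}(a_{j1}).$$
Let $h_j$ be $\chi(\sigma_js)$ minus its $L^2(q_j)$-projection onto quadratics, and set $\phi_j=\lambda s^2/2+h_j$. These sites satisfy (H) with an absolute $L$. By (32), $q$ is their VI solution.

Up to an error exponentially small in $1/v_j$ in each Gaussian $L^p$ norm, the function $H$ of Section 7.1 is
$$\tfrac16\tau_3\mathrm{He}_3+\tfrac1{24}\tau_4\mathrm{He}_4,\qquad\tau_3=\sigma_j\epsilon v_j^{3/2},\quad\tau_4=v_j^2 .$$
For this polynomial,
$$\tfrac12E[zH^2]=\tau_3\tau_4/6,\qquad\tfrac12E[(z^2-1)H^2]=\tau_3^2/2+\tau_4^2/6. \tag{34}$$
So (33) gives
$$r_j=\sigma_j\epsilon v_j^3/6+O(v_j^4),\qquad |w_j|\lesssim\epsilon^2v_j^2+v_j^3 .$$

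**The converse in Theorem 4.** With probability tending to one, Lemma 4 holds, all $v_j\asymp\alpha\asymp d/n$, and $\sum_j|a_{j1}|\asymp\sqrt n$.

Let $\nu$ have the centered sites $\phi_j+b_js$, where $b_j=b_j(0)$ is given by Lemma 2. As an approximation of $\nu$, the Gaussian $q$ has zero mean residuals and variance residuals $O(|w_j|+|r_j|)$. Theorem 1 gives
$$|E_\nu\theta|\lesssim\alpha^{3/2}+\sqrt n\,(\epsilon^2\alpha^3+\alpha^4).$$
If $\alpha$ is small compared with $\epsilon$, Lemmas 2 and 3 give
$$|m-E_\nu\theta|\gtrsim|A^Tb|\ge\sum_ja_{j1}b_j\gtrsim\epsilon\sqrt n\,\alpha^3 .$$
Fix $\epsilon$ small. Then take $d/n$ small enough and $d/n^{2/3}$ large enough that the second bound dominates the first. Since $\hat m=0$, we obtain $|m-\hat m|\gtrsim\sqrt n\,\alpha^3$. ∎

**Sharpness of Theorem 1.** Use the same construction with $d=1$ and $a_j=n^{-1/2}$. Then $\ell\asymp\Delta\asymp1/n$ and $|r|+\sqrt\ell\,|w|=O(n^{-2})$.

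The standardized posterior is proportional to $e^{-z^2/2-nH}$, and $nH''\ge-\lambda/(1+\lambda)$. So (34) applies to $nH$ with $\tau_3\asymp\epsilon n^{-1/2}$ and $\tau_4\asymp n^{-1}$, and the expansion has remainder $O((\tau_3+\tau_4)^3)$. For small fixed $\epsilon$, the mean error is of order $n^{-3/2}\asymp\sqrt\ell\,\Delta$, and the variance error is of order $n^{-1}\asymp\Delta$. Products of independent copies give examples with $\Delta$ arbitrarily large.

### 7.4 Proof of Theorem 5

Here $u_j=X_j\cdot\theta$ and $V=\frac12\theta^TP\theta+\sum_j\phi_j(u_j)$. The logistic sites satisfy $|\phi_j'''|,|\phi_j''''|\le\phi_j''\le1/4$. Below, $\kappa$ denotes positive constants depending only on $L$.

**Locating $q$.** Let $\mathcal B$ be the unit ball about $\theta_0$. With probability tending to one, the following hold:

- Lemma 4 applies to $X/\sqrt n$ and $P/n$.
- $\nabla^2V\succeq\kappa nI$ on $\mathcal B$, by [KR, Lemma 3.3].
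- $|\nabla V(\theta_0)|=o(n)$, since its mean square is $O(nd)$.

By convexity,
$$V(\theta)-V(\theta_0)\gtrsim n|\theta-\theta_0|\qquad\text{outside }\mathcal B. \tag{35}$$
So a KL minimizer exists, and it satisfies (32). If $\theta_*$ minimizes $V$, then
$$E_q[V-\min V]\le E_q[\nabla V\cdot(\theta-\theta_*)]=d=o(n).$$
Hence $q(\mathcal B)>1/2$. This implies $\hat m\in\mathcal B$ and $\hat S^{-1}=E_q\nabla^2V\asymp nI$. It follows that $v_j\lesssim\alpha$ and, by Lemma 4, $\Delta\lesssim\alpha$. Since $\log\phi_j''$ is 1-Lipschitz, we also have $\lambda_j\asymp\phi_j''(\hat u_j)$.

**A strongly log-concave surrogate.** Fix $\chi\in C_c^\infty$ with $\chi(x)=x$ on $[-1,1]$. Let $\bar\phi_j$ agree with $\phi_j$ on $|s-\hat u_j|\le1$ and satisfy
$$\bar\phi_j''(s)=\phi_j''\big(\hat u_j+\chi(s-\hat u_j)\big)\ge\kappa\lambda_j,$$
where we take $\kappa\le1$. Call the resulting posterior $\bar\pi$.

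Move $\kappa\lambda_js^2/2$ from each site into the Gaussian factor, whose precision becomes $\asymp nI$. After whitening, $\bar\pi$ satisfies (H) with $\ell\lesssim\alpha$, and $q$ is a site approximation of it.

The modification affects the integrals in Section 7.1 only on $|z|\ge v_j^{-1/2}$, where the same Gaussian envelope applies. So the bounds $|r_j|\lesssim\alpha^3$ and $|w_j|\lesssim\alpha^2$ persist. Theorem 1 gives the claimed estimates with $\bar\pi$ in place of $\pi$.

**Removing the modification.** Since $d\le n^{5/6}$, these estimates imply $\max_j|E_{\bar\pi}u_j-\hat u_j|\lesssim\sqrt\alpha$. Let $\mathcal K_x=\{\max_j|u_j-\hat u_j|\le x\}$. Concentration gives
$$\bar\pi(\mathcal K_{1/2})\ge1-2ne^{-\kappa/\alpha}.$$
The measures $\pi$ and $\bar\pi$ are proportional on $\mathcal K_1$. The function $x\mapsto\log\pi(\mathcal K_x)$ is concave by Prékopa's theorem. Extrapolating from $x=1/2$ and $x=1$,
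$$\log\frac{\pi(\mathcal K_{n^2})}{\pi(\mathcal K_1)}\lesssim n^3e^{-\kappa/\alpha}.$$

Outside $\mathcal K_{n^2}$ we have $|\theta-\theta_0|\ge n$. By (35) and the bound $V-V(\theta_0)\lesssim n$ on $\mathcal B$, we have $\pi(|\theta-\theta_0|\ge x)\le e^{-\kappa nx}$ for $x\ge n$.

Thus both $\pi$ and $\bar\pi$ give $\mathcal K_1^c$ a mass smaller than any power of $1/n$, and both have polynomially bounded fourth moments. Their means and covariances therefore differ by less than any power of $1/n$. ∎
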